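\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]

\newcommand{\rist}{\operatorname{Rist}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\mathcal S}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{problem}[defin]{Problem}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}

\title{Micro-supported actions, ideals of group algebras\\ and the Wiener property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
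A locally compact group $G$ is Wiener if every proper closed two-sided ideal of $L^1(G)$ is annihilated by a non-zero unitary representation. We prove that a countable simple group is Wiener whenever it has a faithful, micro-supported and extremely proximal action on a compact space. Hence Wiener groups need not be amenable: Thompson's groups $T$ and $V$ are finitely presented examples. The proof treats a non-zero ideal as one treats a confined subgroup. We also embed every countable group in a $2$-generated group whose group algebra, over any field, has no proper non-zero ideal besides the augmentation ideal. This gives finitely generated examples for a question of Kaplansky.
\end{abstract}

\section{Introduction}

Consider the convolution algebra $L^1(G)$ of a locally compact group $G$. By an \textbf{ideal} we always mean a two-sided ideal. The closed ideals of $L^1(G)$ are exactly the closed subspaces that are invariant under left and right translations. The group $G$ is called \textbf{Wiener} if every proper closed ideal of $L^1(G)$ is annihilated by some non-zero unitary representation of $G$ \cite{Leptin}. The name comes from Wiener's Tauberian theorem, which in this language says that abelian groups are Wiener. We address the following question.

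\begin{problem}\label{prob}
Is every Wiener group amenable?
\end{problem}

The known results point to a positive answer. Compact extensions of nilpotent groups \cite{Ludwig}, semidirect products of abelian groups \cite{Leptin} and compactly generated groups of polynomial growth \cite{Losert} are Wiener, and they are all amenable. Non-compact connected semisimple Lie groups are not Wiener, by a result of Duflo recorded in \cite{Leptin}. Recently Carter and White \cite{CW} showed that the property also fails for non-abelian split reductive groups over non-archimedean local fields, and for closed non-compact boundary-transitive automorphism groups of locally finite graphs with infinitely many ends. Moreover the symmetry of $L^1(G)$, a condition that has long been studied alongside the Wiener property, does imply amenability \cite{SW}. We know of no non-amenable group that has been shown to be Wiener.

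Our main result is a dynamical criterion that produces many such groups. Let $G$ act by homeomorphisms on a compact Hausdorff space $X$. For an open set $\alpha\subseteq X$, we write $\rist(\alpha)$ for its \textbf{rigid stabilizer}, the group of elements of $G$ that fix every point outside $\alpha$. The action is \textbf{micro-supported} if $\rist(\alpha)$ is non-trivial whenever $\alpha$ is non-empty. It is \textbf{extremely proximal} if every closed set $C\neq X$ can be mapped into every non-empty open set by some element of $G$.

\begin{thm}\label{thm:main}
Let $G$ be a countable discrete group with a faithful, micro-supported and extremely proximal action on a non-empty compact Hausdorff space. If every proper quotient of $G$ is Wiener, for instance if $G$ is simple, then $G$ is Wiener.
\end{thm}

An action as in the theorem preserves no probability measure, so $G$ is never amenable. The basic examples are Thompson's groups $T$ and $V$, which are finitely presented and simple. For them the Tauberian theorem takes a particularly short form.

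\begin{cor}\label{cor:Thompson}
Let $G$ be one of Thompson's groups $T$ and $V$, and let $f\in\ell^1(G)$. The two-sided translates of $f$ span a dense subspace of $\ell^1(G)$ if and only if $\sum_{g}f(g)\neq0$. In particular $T$ and $V$ are non-amenable Wiener groups, and Problem~\ref{prob} has a negative answer.
\end{cor}

Equivalently, the ideal $\ell^1_0(G)$ of functions with sum zero is the only maximal ideal of $\ell^1(G)$. This can be compared with the theorem of Brix, Bruce, Li and Scarparo \cite{BBLS} that the reduced $C^*$-algebra of $T$ has a unique maximal ideal. Results of that kind do not give the Wiener property, whose content is that a proper closed ideal of $\ell^1(G)$ cannot become dense in the full $C^*$-algebra.

The method comes from the theory of confined subgroups. A subgroup of a discrete group $G$ is \textbf{confined} if some finite subset of $G\setminus\{e\}$ meets all of its conjugates. Hartley and Zalesskii \cite{HZ} introduced this notion to study ideals in group rings of locally finite groups. Our model is the proof by Caprace, Le~Boudec and Matte~Bon \cite{CLM} that a group with a faithful piecewise minimal-strongly-proximal action has no relatively amenable confined subgroup. They use commuting rigid stabilizers to turn confinement into a bound on a number of finite orbits. They then pass to the extremal case, and contract towards a point to obtain a limit in the Chabauty space. We follow the same three steps, with the Chabauty space replaced by the unit ball of $\ell^\infty(G)$. The first step gives a version for ideals of the commutator lemma of Le~Boudec and Matte~Bon \cite{LM}; see Proposition~\ref{prop:commutator}.

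The groups of Theorem~\ref{thm:main} still have non-zero ideals of infinite codimension, such as the annihilator of the permutation module on an orbit in $X$. Kaplansky \cite{Kaplansky} asked for which groups $G$ and fields $K$ the augmentation ideal of the group algebra $KG$ is simple. Bonvallet, Hartley, Passman and Smith \cite{BHPS} proved that this holds for algebraically closed groups and for P.~Hall's universal group, and many other locally finite examples followed \cite{Zalesskii}. None of these groups is finitely generated, and we have not found an infinite finitely generated example in the literature. The mechanism behind Proposition~\ref{prop:commutator} involves only finitely many relations at a time. It can therefore be imposed on a finitely generated group by small cancellation.

\begin{thm}\label{thm:three}
Every countable group embeds in an infinite $2$-generated group $G$ with the following properties.
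\begin{enumerate}[label=(\roman*)]
\item For every field $K$, the only ideals of $KG$ are $0$, the augmentation ideal and $KG$.
\item The only closed ideals of $\ell^1(G)$ are $0$, $\ell^1_0(G)$ and $\ell^1(G)$.
\end{enumerate}
\end{thm}

By (ii), every countable group is a subgroup of a finitely generated Wiener group. Moreover, every proper closed ideal of $\ell^1(G)$ is equal to the kernel of a unitary representation. By Malliavin's theorem, this happens for no infinite abelian group \cite[\S7.6]{Rudin}. We do not know whether a group satisfying (i) and (ii) can be infinite and finitely presented.

\bigskip

Section~\ref{sec:prelim} contains the one analytic ingredient, Proposition~\ref{prop:spectral}. It turns the statement that a certain product lies outside an ideal into the existence of a functional of norm one with prescribed symmetries. The control of the norm is what allows us to take limits. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Corollary~\ref{cor:Thompson} in Section~\ref{sec:Thompson}. Section~\ref{sec:three} proves Theorem~\ref{thm:three} and does not depend on those two sections.

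\section{Preliminaries}\label{sec:prelim}

From now on all groups are discrete. The derived subgroup of a group $H$ is denoted by $H'$. We identify $g\in G$ with the Dirac function at $g$, and we write $1$ for the unit of $\ell^1(G)$ or $KG$. If $I$ is an ideal in one of these algebras, then
\[ N(I)=\{g\in G \mid 1-g\in I\} \]
is a normal subgroup of $G$.

A function $\varphi\in\ell^\infty(G)$ is viewed as the functional $\varphi(f)=\sum_g f(g)\varphi(g)$ on $\ell^1(G)$. The annihilator $I^\perp$ of a closed ideal $I$ is weak$^*$-closed and invariant under left and right translations. If $I^\perp$ contains a non-zero positive definite function $\varphi$, then the GNS representation $(\pi,\xi)$ of $\varphi$ annihilates $I$. Indeed,
\[ \langle\pi(f)\pi(g)\xi,\pi(h)\xi\rangle=\varphi(h^{-1}fg)=0 \qquad (f\in I,\ g,h\in G). \]

\begin{defin}
For a closed ideal $I$ of $\ell^1(G)$, we set
\[ \St(I)=\{\varphi\in I^\perp \mid \varphi(e)=1=\|\varphi\|_\infty\}. \]
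We say that $s\in G$ is an \textbf{eigenelement} of $\varphi\in\St(I)$, with \textbf{eigenvalue} $z\in\C$, if $\varphi(sg)=\varphi(gs)=z\varphi(g)$ for all $g\in G$.
\end{defin}

The set $\St(I)$ is invariant under conjugation and compact for pointwise convergence. It plays the role of a closed invariant subset of the Chabauty space. The next lemma says that it is confined as soon as $I\neq0$.

\begin{lem}\label{lem:confined}
Let $I$ be a non-zero closed ideal of $\ell^1(G)$. There is a finite set $P\subseteq G\setminus\{e\}$ such that no element of $\St(I)$ vanishes identically on $P$.
\end{lem}

\begin{proof}
By translating and rescaling, we find $f\in I$ with $f(e)=1$. Choose $P$ such that $\sum_{g\notin P\cup\{e\}}|f(g)|<1$. If $\varphi\in\St(I)$ vanished on $P$, we would have $|\varphi(f)-1|<1$, whereas $\varphi(f)=0$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $\varphi\in\St(I)$ and $s,g\in G$. If $s$ and $gsg^{-1}$ are eigenelements of $\varphi$ with distinct eigenvalues, then $\varphi(g)=0$.
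\end{lem}

\begin{proof}
If $z$ and $z'$ are the two eigenvalues, then $z\varphi(g)=\varphi(gs)=\varphi(gsg^{-1}\cdot g)=z'\varphi(g)$.
\end{proof}

Let $H$ be an abelian group with dual group $\widehat H$. For $f\in\ell^1(H)$ put $\hat f(\chi)=\sum_s f(s)\chi(s)$. We use three classical facts.
\begin{enumerate}[label=(A\arabic*)]
\item If $Z\subseteq\widehat H$ is closed and $U\supseteq Z$ is open, there is $h\in\ell^1(H)$ with $\hat h=1$ on $Z$ and $\hat h=0$ outside $U$ \cite[\S2.6]{Rudin}.
\item A finite union $Y$ of closed subgroups of $\widehat H$ is a set of synthesis. That is, every $f\in\ell^1(H)$ with $\hat f|_Y=0$ is a norm limit of functions whose transforms vanish on neighbourhoods of $Y$ \cite[\S7.5]{Rudin}.
\item Every non-zero weak$^*$-closed translation-invariant subspace of $\ell^\infty(H)$ contains a character. This is the dual form of Wiener's theorem \cite[\S7.2]{Rudin}.
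\end{enumerate}

\begin{prop}\label{prop:spectral}
Let $I$ be a closed ideal of $\ell^1(G)$, let $H\leq G$ be a finitely generated abelian subgroup, and let $t_1,\dots,t_n\in H$ satisfy
\[ (1-t_1)\cdots(1-t_n)\notin I. \]
Then there are $\chi\in\widehat H$ and $\varphi\in\St(I)$ such that $\chi(t_i)\neq1$ for all $i$, and every $s\in H$ is an eigenelement of $\varphi$ with eigenvalue $\chi(s)$.
\end{prop}

\begin{proof}
The ideal $I$ is proper, so $\mathcal A=\ell^1(G)/I$ is a non-zero unital Banach algebra. Let $\mathcal B$ be the closure of the image of $\ell^1(H)$ in $\mathcal A$. It is commutative, and its Gelfand spectrum identifies with a closed subset $Z$ of $\widehat H$. Set
\[ y=(1-t_1)\cdots(1-t_n),\qquad Y=\bigcup_{i=1}^n\{\chi\in\widehat H\mid\chi(t_i)=1\}. \]

We claim that $Z\not\subseteq Y$. Assume otherwise, and let $f\in\ell^1(H)$ be such that $\hat f$ vanishes on a neighbourhood of $Y$. By (A1) there is $h\in\ell^1(H)$ with $\hat h=1$ on $Z$ and $fh=0$. The image of $h$ is invertible in $\mathcal B$, so $f\in I$. Now $\hat y$ vanishes on $Y$, so by (A2) the element $y$ is a limit of such functions $f$. Hence $y\in I$, against the hypothesis. This proves the claim.

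Fix $\chi\in Z\setminus Y$ and a F{\o}lner sequence $(F_k)$ in $H$, and put
\[ u_k=\frac1{|F_k|}\sum_{s\in F_k}\chi(s)^{-1}s. \]
Then $\|u_k\|_1=1$ and $\hat u_k(\chi)=1$. For $s\in H$ we have $su_k=u_ks$ and $\|su_k-\chi(s)u_k\|_1\to0$. Since $\chi$ defines a character of $\mathcal B$, the image of $u_k^2$ in $\mathcal A$ has norm exactly $1$. By the Hahn--Banach theorem there is $\psi_k\in I^\perp$ with $\|\psi_k\|_\infty=1$ and $\psi_k(u_k^2)=1$. The function
\[ \varphi_k(g)=\psi_k(u_k\,g\,u_k) \]
belongs to $\St(I)$. For $s\in H$ and $g\in G$, both $|\varphi_k(sg)-\chi(s)\varphi_k(g)|$ and $|\varphi_k(gs)-\chi(s)\varphi_k(g)|$ are at most $\|su_k-\chi(s)u_k\|_1$. So any cluster point $\varphi$ of $(\varphi_k)$ has the required properties.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $G$ act by homeomorphisms on a Hausdorff space $X$. We write $\Fix(\beta)$ for the pointwise fixator of a subset $\beta$, and $G_x$ for the stabilizer of a point $x$. The point $x$ is \textbf{regular} if every element of $G_x$ fixes a neighbourhood of $x$ pointwise. If $G$ is countable and $X$ is compact and non-empty, regular points exist by Baire's theorem. Indeed, a non-regular point lies in the boundary of the fixed-point set of some element, and such a boundary is closed and nowhere dense.

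We shall prove the following dichotomy.

\begin{thm}\label{thm:dichotomy}
Let $G$ have a faithful, micro-supported and extremely proximal action on a compact Hausdorff space $X$, and let $x\in X$ be a regular point. For every proper closed ideal $I$ of $\ell^1(G)$, at least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The normal subgroup $N(I)$ is non-trivial.
\item There is a unitary character $\theta$ of $G_x$ whose extension by zero to $G$ belongs to $I^\perp$.
\end{enumerate}
\end{thm}

Let us first check that this implies Theorem~\ref{thm:main}. In case (i), put $N=N(I)$. The kernel of the quotient map $\ell^1(G)\to\ell^1(G/N)$ is the closed span of the elements $g(1-n)$ with $g\in G$ and $n\in N$, so it is contained in $I$. Thus $I$ is the preimage of a proper closed ideal of $\ell^1(G/N)$. Since $G/N$ is Wiener, $I$ is annihilated by a non-zero unitary representation. In case (ii), the extension of $\theta$ by zero is a non-zero positive definite function in $I^\perp$, and we reach the same conclusion.

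We need two preliminary statements. The first is algebraic.

\begin{lem}\label{lem:normal}
Let $I$ be an ideal of $\ell^1(G)$, let $L_1,\dots,L_n$ be pairwise commuting subgroups of $G$, and let $S_i\subseteq L_i$ be subsets. Assume that $(1-t_1)\cdots(1-t_n)\in I$ whenever $t_i\in S_i$ for all $i$. Then the same holds whenever each $t_i$ lies in the normal closure of $S_i$ in $L_i$.
\end{lem}

\begin{proof}
Fix $i$ and elements $t_j\in L_j$ for $j\neq i$, and put $y=\prod_{j\neq i}(1-t_j)$. The elements $t\in L_i$ with $ty\equiv y$ modulo $I$ form a subgroup. It is normal in $L_i$, because $y$ commutes with $L_i$. We may therefore replace the sets $S_i$ by their normal closures, one index at a time.
\end{proof}

Let $n\geq1$. We call an $n$-tuple $(\alpha_1,\dots,\alpha_n)$ of pairwise disjoint non-empty open subsets of $X$ \textbf{null} for an ideal $I$ if
\[ (1-t_1)\cdots(1-t_n)\in I\qquad\text{for all } t_1\in\rist(\alpha_1)',\ \dots,\ t_n\in\rist(\alpha_n)'. \]
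For example, such a product kills the Dirac function at any point of $X^{n-1}$, because one of the sets $\alpha_i$ contains no coordinate of that point. The existence of a null tuple is our substitute for the bound on the number of finite orbits in \cite{CLM}.

\begin{prop}\label{prop:commutator}
Let $G$ be a non-trivial group acting faithfully on a Hausdorff space $X$ without isolated points. Every non-zero closed ideal $I$ of $\ell^1(G)$ admits a null tuple.
\end{prop}

\begin{proof}
Let $P=\{g_1,\dots,g_n\}$ be given by Lemma~\ref{lem:confined}. Enlarging it if necessary, we may assume $n\geq1$. The set of points moved by $g_i$ is open and non-empty, hence infinite. So we can choose points $x_1,\dots,x_n$ successively in such a way that the $2n$ points $x_i$, $g_ix_i$ are distinct. Choose open neighbourhoods $\alpha_i$ of $x_i$ such that the $2n$ sets $\alpha_i$, $g_i\alpha_i$ are pairwise disjoint.

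Take arbitrary elements $s_i\in\rist(\alpha_i)$. The $2n$ elements $s_i$ and $g_is_ig_i^{-1}$ are supported in disjoint sets, so they generate an abelian group $H$. Put $c_i=s_i^{-1}g_is_ig_i^{-1}\in H$. We claim that
\begin{equation}\label{eq:product}
(1-c_1)\cdots(1-c_n)\in I.
\end{equation}
If not, Proposition~\ref{prop:spectral} provides $\varphi\in\St(I)$ such that, for every $i$, the elements $s_i$ and $g_is_ig_i^{-1}$ are eigenelements of $\varphi$ with distinct eigenvalues. By Lemma~\ref{lem:vanish}, $\varphi$ vanishes on $P$. This contradicts the choice of $P$, so \eqref{eq:product} holds.

Now apply Lemma~\ref{lem:normal} to the pairwise commuting groups $L_i=\rist(\alpha_i\cup g_i\alpha_i)$ and the subsets
\[ S_i=\{s^{-1}g_isg_i^{-1}\mid s\in\rist(\alpha_i)\}. \]
For $r,s\in\rist(\alpha_i)$, the element $g_isg_i^{-1}$ commutes with $r$ and $s$. Hence $[r,s^{-1}g_isg_i^{-1}]=[r,s^{-1}]$. The normal closure of $S_i$ in $L_i$ therefore contains $\rist(\alpha_i)'$, and $(\alpha_1,\dots,\alpha_n)$ is null.
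\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Since the action is faithful and micro-supported, $X$ has no isolated point. Moreover $\rist(\alpha)'$ is non-trivial for every non-empty open set $\alpha$. To see this, take a non-trivial $g\in\rist(\alpha)$ and a non-empty open set $\beta\subseteq\alpha$ with $g\beta\cap\beta=\varnothing$. Then $g$ commutes with no non-trivial element of $\rist(\beta)$.

If $I=0$, then (ii) holds with $\theta=1$. Assume $I\neq0$. By Proposition~\ref{prop:commutator} there is a null tuple $(\alpha_1,\dots,\alpha_n)$, and we choose one with $n$ minimal. If $n=1$, then $N(I)$ contains $\rist(\alpha_1)'$ and (i) holds. We assume from now on that $n\geq2$, and we prove (ii).

\medskip\noindent\emph{Step 1: using the minimality of $n$.}
The tuple $(\alpha_1,\dots,\alpha_{n-1})$ is not null. So there are $t_i\in\rist(\alpha_i)'$, for $i<n$, such that
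\[ y=(1-t_1)\cdots(1-t_{n-1})\notin I. \]
The $t_i$ commute. By Proposition~\ref{prop:spectral} there is $\varphi\in\St(I)$ for which each $t_i$ is an eigenelement with eigenvalue $z_i\neq1$. Put $c=\prod_{i<n}(1-z_i)$, which is non-zero.

Let $t\in\rist(\alpha_n)'$. The element $y(1-t)=(1-t)y$ belongs to $I$. For every $g\in G$ we thus have
\begin{align*}
0&=\varphi\big(y(1-t)g\big)=c\,\big(\varphi(g)-\varphi(tg)\big),\\
0&=\varphi\big(g(1-t)y\big)=c\,\big(\varphi(g)-\varphi(gt)\big).
\end{align*}
So every element of $\rist(\alpha_n)'$ is an eigenelement of $\varphi$ with eigenvalue $1$.

\medskip\noindent\emph{Step 2: contracting towards $x$.}
The closed set $C=X\setminus\alpha_n$ is different from $X$ and contains $\alpha_1$. For every open neighbourhood $\beta$ of $x$, choose $k_\beta\in G$ with $k_\beta C\subseteq\beta$, and set
\[ \varphi_\beta(g)=\varphi(k_\beta^{-1}gk_\beta),\qquad t_\beta=k_\beta t_1k_\beta^{-1}. \]
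Then $\varphi_\beta\in\St(I)$. Since $k_\beta^{-1}\Fix(\beta)k_\beta\leq\rist(\alpha_n)$ and $k_\beta\alpha_1\subseteq\beta$, Step~1 gives the following.
\begin{enumerate}[label=(\alph*)]
\item Every element of $\Fix(\beta)'$ is an eigenelement of $\varphi_\beta$ with eigenvalue $1$.
\item The element $t_\beta$ lies in $\rist(\beta)'$, and it is an eigenelement of $\varphi_\beta$ with eigenvalue $z_1\neq1$.
\end{enumerate}
Let $\psi\in\St(I)$ be a cluster point of the net $(\varphi_\beta)$, where the neighbourhoods are ordered by reverse inclusion.

As $x$ is regular, $G_x$ is the directed union of the groups $\Fix(\beta)$. Hence $G_x'$ is the directed union of the groups $\Fix(\beta)'$. By (a), $\psi$ is invariant under left and right translations by $G_x'$.

Let $g\in G\setminus G_x$. For all small enough $\beta$ we have $g\beta\cap\beta=\varnothing$, and then
\[ gt_\beta g^{-1}\in\rist(g\beta)'\leq\Fix(\beta)'. \]
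By (a), (b) and Lemma~\ref{lem:vanish}, we get $\varphi_\beta(g)=0$ for those $\beta$. Hence $\psi$ vanishes outside $G_x$.

\medskip\noindent\emph{Step 3: extracting a character.}
Consider the functions in $I^\perp$ that vanish outside $G_x$ and are invariant under translations by $G_x'$. They identify with a weak$^*$-closed translation-invariant subspace of $\ell^\infty(G_x/G_x')$. This subspace is non-zero, because it contains $\psi$ and $\psi(e)=1$. By (A3) it contains a character, which proves (ii).
\end{proof}

Discreteness cannot be dropped from Theorem~\ref{thm:main}. Take the group of type-preserving automorphisms of a regular tree of finite degree at least $3$, with its usual locally compact topology. It is simple by a theorem of Tits, and its action on the boundary is faithful, micro-supported and extremely proximal. By \cite{CW} it is not Wiener.

\section{Thompson's groups}\label{sec:Thompson}

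\subsection{Definitions}

Our reference for this subsection is \cite{CFP}. The group $V$ consists of the homeomorphisms of $\{0,1\}^{\mathbf N}$ that are locally given by replacing one prefix with another. It acts transitively on the proper non-empty clopen sets, and the pointwise fixator of such a set is isomorphic to $V$.

The group $T$ consists of the orientation-preserving piecewise affine homeomorphisms of $\mathbf R/\Z$ that preserve the dyadic points, have dyadic breakpoints, and have slopes in $2^{\Z}$. It acts transitively on the arcs with two distinct dyadic endpoints. The pointwise fixator of such an arc is a copy of Thompson's group $F$, acting on the complementary arc. Its derived subgroup consists of its elements that are trivial near both endpoints.

Both $T$ and $V$ are finitely presented, infinite and simple. By the facts just recalled, their actions are faithful, micro-supported and extremely proximal.

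\subsection{Application of Theorem~\ref{thm:dichotomy}}

When the stabilizer of a regular point is perfect, the two cases of the dichotomy lead to the same conclusion.

\begin{prop}\label{prop:unique}
In the setting of Theorem~\ref{thm:dichotomy}, assume that $G$ is simple and $G_x$ is perfect. Then every proper closed ideal $I$ of $\ell^1(G)$ is contained in $\ell^1_0(G)$.
\end{prop}

\begin{proof}
In case (i) of Theorem~\ref{thm:dichotomy} we have $N(I)=G$. Then $I$ contains $\ell^1_0(G)$, which has codimension one, so $I=\ell^1_0(G)$. In case (ii) the character $\theta$ is trivial. So $I^\perp$ contains the indicator function of $G_x$, and hence that of every coset $gG_x$. An element of $I$ then has sum zero on each coset, and therefore on $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Thompson}]
Let $x$ be a regular point. If $G=V$, then $G_x$ is a directed union of copies of $V$, so it is perfect. If $G=T$, then $G_x$ is the directed union of the groups $\Fix(\beta)$, where $\beta$ runs over the open arcs around $x$ with distinct dyadic endpoints. We have $\Fix(\beta)\leq\Fix(\gamma)'$ whenever $\overline\gamma\subseteq\beta$, so $G_x$ is perfect in this case too.

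The closed span of the two-sided translates of $f$ is a closed ideal. By Proposition~\ref{prop:unique}, it is proper if and only if $f\in\ell^1_0(G)$. The same proposition shows that the trivial representation annihilates every proper closed ideal, so $G$ is Wiener.

Finally, suppose that $G$ preserves a probability measure on $X$. Among three disjoint non-empty open sets, one has measure at most $1/3$. Its complement has measure at least $2/3$ and can be mapped into it, which is absurd. So $G$ is not amenable.
\end{proof}

\section{Group algebras with three ideals}\label{sec:three}

In Proposition~\ref{prop:commutator}, the rigid stabilizers supplied one abelian group containing an element $s_i$ together with its conjugate by $g_i$, for all $i$ at once. To prove Theorem~\ref{thm:three} we create finite subgroups with the same feature.

\subsection{Separating characters}

Let $p$ be a prime, let $Q$ be a finite $p$-subgroup of a group $\Gamma$, and let $\chi\colon Q\to\Z/p\Z$ be a homomorphism. We say that $(Q,\chi)$ \textbf{separates} $g\in\Gamma$ if there is $s\in Q$ with $gsg^{-1}\in Q$ and $\chi(gsg^{-1})\neq\chi(s)$.

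Let $K$ be an algebraically closed field of characteristic different from $p$, and fix a primitive $p$-th root of unity $\zeta\in K$. The element
\[ q_\chi=\frac1{|Q|}\sum_{s\in Q}\zeta^{-\chi(s)}s \]
is a non-zero idempotent of $KQ$, and $sq_\chi=q_\chi s=\zeta^{\chi(s)}q_\chi$ for $s\in Q$. If $K=\C$, then $\|q_\chi\|_1=1$. Computing $q_\chi gsq_\chi$ in two ways, as in Lemma~\ref{lem:vanish}, we obtain
\begin{equation}\label{eq:separate}
q_\chi\,g\,q_\chi=0\qquad\text{whenever $(Q,\chi)$ separates $g$.}
\end{equation}

The next lemma is a finite form of the wreath product argument of \cite{BHPS}.

\begin{lem}\label{lem:finite}
Let $Q$ be a finite group and $p$ a prime. Then $Q$ embeds in a finite simple group $\Sigma$, of order divisible by $6$, with the following property. If $K$ is algebraically closed of characteristic different from $p$, and $J$ is an ideal of $K\Sigma$ with $J\cap KQ\neq0$, then $N(J)=\Sigma$.
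\end{lem}

\begin{proof}
Let $E$ be the $\F_p$-vector space with basis $(b_g)_{g\in Q}$, and embed $Q$ in $\GL(E)$ by left translation of the indices. Let $\Sigma$ be an alternating group of degree at least $5$ containing $E\rtimes\GL(E)$. Let $\lambda\colon E\to\F_p$ be the coefficient of $b_e$. Since $gb_eg^{-1}=b_g$, the pair $(E,\lambda)$ separates every $g\in Q\setminus\{e\}$.

The ideal $J$ contains some $f\in KQ$ with $f(e)=1$. By \eqref{eq:separate} it contains $q_\lambda fq_\lambda=q_\lambda$. The group $\GL(E)$ is transitive on the non-zero linear forms $\mu$ on $E$. So $J$ contains all the corresponding idempotents $q_\mu$, and also their sum $1-q_0$. For $s\in E$ we have $1-s=(1-s)(1-q_0)\in J$. Thus $N(J)$ contains $E$, and by simplicity it is equal to $\Sigma$.
\end{proof}

\subsection{Relatively hyperbolic groups}

In this subsection, ambient groups and peripheral subgroups are finitely generated. A subgroup $L\leq\Gamma$ is \textbf{almost malnormal} if $L\cap\gamma L\gamma^{-1}$ is finite for all $\gamma\in\Gamma\setminus L$. Two elements of infinite order are \textbf{commensurable} if they have conjugate non-zero powers. For $f\in\Gamma$ of infinite order, we put
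\[ E_\Gamma(f)=\{\gamma\in\Gamma\mid\gamma f^m\gamma^{-1}=f^{\pm m}\text{ for some }m\geq1\}. \]
Let $\Gamma$ be hyperbolic relative to $C$. Following \cite{OsinSC}, we call a subgroup \textbf{suitable} if it contains two non-commensurable elements $f_1,f_2$ of infinite order, neither conjugate into $C$, such that $E_\Gamma(f_1)\cap E_\Gamma(f_2)=\{e\}$.

We use the following results.
\begin{enumerate}[label=(R\arabic*)]
\item Consider a finite graph of groups with finite edge groups, in which one vertex group is $H$ and the others are finite. Its fundamental group is hyperbolic relative to $H$ \cite{Bowditch}.
\item Peripheral subgroups are almost malnormal, and finite ones may be discarded \cite[Prop.~2.36 and Th.~2.40]{OsinMem}. If $\Gamma$ is hyperbolic relative to $H$, and $H$ is hyperbolic relative to $C$, then $\Gamma$ is hyperbolic relative to $C$ \cite[Cor.~1.14]{DS}.
\item Let $\Gamma$ be hyperbolic relative to $H$, and give $\Gamma$ the word metric defined by the union of $H$ and a finite generating set. If $L\leq\Gamma$ is finitely generated, almost malnormal and quasi-isometrically embedded for this metric, then $\Gamma$ is hyperbolic relative to $\{H,L\}$ \cite[Th.~1.5]{OsinElem}.
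\item Let $\Gamma$ be hyperbolic relative to $\{H,L\}$. There is a finite set $\mathcal F\subseteq\Gamma\setminus\{e\}$ with the following property. If $N$ is a normal subgroup of $L$ disjoint from $\mathcal F$, then $H$ and $L/N$ embed naturally in $\Gamma/\langle\!\langle N\rangle\!\rangle$, and this quotient is hyperbolic relative to $\{H,L/N\}$ \cite[Th.~1.1]{OsinFill}.
\item Let $\Gamma$ be hyperbolic relative to $C$, and let $S\leq\Gamma$ be suitable. There is an epimorphism $\eta\colon\Gamma\to\overline\Gamma$, injective on $C$, such that $\overline\Gamma$ is hyperbolic relative to $\eta(C)$, the subgroup $\eta(S)$ is suitable, and $\eta(S)=\overline\Gamma$. This is \cite[Th.~2.4]{OsinSC}, applied to a finite generating set of $\Gamma$.
\end{enumerate}

The main step of the construction is to separate a finite subset of a group $H$ inside an overgroup that is hyperbolic relative to $H$.

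\begin{prop}\label{prop:separate}
Let $H$ be a finitely generated group, let $A\subseteq H\setminus\{e\}$ be finite and symmetric, and let $p$ be a prime. Then $H$ embeds in a finitely generated group $H^+$, hyperbolic relative to $H$, in which some pair $(Q,\chi)$, with $Q$ a finite $p$-group, separates every element of $A$.
\end{prop}

\begin{proof}
Consider the graph with vertex set $H$ whose edges are the pairs $\{h,ha\}$ with $h\in H$ and $a\in A$. To each edge $\varepsilon=\{h,k\}$ we attach a group $M_\varepsilon\cong(\Z/p\Z)^2$ with basis $s_{h,k}$, $s_{k,h}$. Let $W$ be the free product of all the $M_\varepsilon$, and let
\[ \Gamma=W\rtimes H,\qquad\text{where } g\,s_{h,k}\,g^{-1}=s_{gh,gk}. \]
There are finitely many $H$-orbits of edges, and each edge stabilizer $H_\varepsilon$ has order at most $2$. The group $\Gamma$ is obtained from $H$ by amalgamating the finite group $M_\varepsilon\rtimes H_\varepsilon$ along $H_\varepsilon$, for one edge $\varepsilon$ in each orbit. By (R1), $\Gamma$ is hyperbolic relative to $H$. Let $\mathcal T$ be the Bass--Serre tree of this splitting.

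For $h\in H$, let $L_h\leq W$ be the free product of the finitely many $M_\varepsilon$ with $h\in\varepsilon$. Put $L=L_e$, so that $hLh^{-1}=L_h$. We check that $L$ satisfies the hypotheses of (R3).

Since $L$ lies in the normal subgroup $W$, it meets every conjugate of $H$ trivially. So $L$ acts on $\mathcal T$ with finite vertex stabilizers. Being finitely generated, it acts cocompactly on a subtree. Hence its orbit maps to $\mathcal T$ are quasi-isometric embeddings. The orbit map $\Gamma\to\mathcal T$ at the vertex corresponding to $H$ is Lipschitz for the metric of (R3). It follows that $L$ is quasi-isometrically embedded for that metric.

Now let $\gamma=wh\in\Gamma\setminus L$, with $w\in W$ and $h\in H$. Then $L\cap\gamma L\gamma^{-1}=L\cap wL_hw^{-1}$. If $h=e$, this group is trivial, because a free factor of $W$ is malnormal in $W$. If $h\neq e$, let $r\colon W\to L$ be the retraction that kills the other free factors. Then
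\[ L\cap wL_hw^{-1}\leq r(w)\,r(L_h)\,r(w)^{-1}. \]
At most one edge contains both $e$ and $h$, so $r(L_h)$ is finite. Thus $L$ is almost malnormal, and $\Gamma$ is hyperbolic relative to $\{H,L\}$ by (R3).

Define a homomorphism $\chi\colon L\to\Z/p\Z$ by $\chi(s_{e,a})=1$ and $\chi(s_{a,e})=0$ for $a\in A$. The group $L$ is residually a finite $p$-group. Indeed, the kernel of its map onto the direct product of its free factors is a finitely generated free group of $p$-power index, and the characteristic subgroups of $p$-power index in such a free group intersect trivially. So there is a normal subgroup $N$ of $p$-power index in $L$ that is contained in $\ker\chi$ and avoids the finite set of (R4).

Set $H^+=\Gamma/\langle\!\langle N\rangle\!\rangle$ and $Q=L/N$. By (R4) and (R2), the groups $H$ and $Q$ embed in $H^+$, which is hyperbolic relative to $H$. The homomorphism $\chi$ descends to $Q$. For $a\in A$ we have
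\[ a\,s_{e,a^{-1}}\,a^{-1}=s_{a,e},\qquad \chi(s_{e,a^{-1}})=1,\qquad\chi(s_{a,e})=0. \]
Hence $(Q,\chi)$ separates $a$.
\end{proof}

\subsection{The limit group}

We now iterate Proposition~\ref{prop:separate}, following the direct limit scheme of Osin \cite{OsinSC}.

\begin{prop}\label{prop:limit}
Every finitely generated infinite group $C$ embeds in a $2$-generated group $G$ with the following property. For every algebraically closed field $K$ and every finite set $A\subseteq G\setminus\{e\}$, there is an idempotent $q\in KG$ such that:
\begin{enumerate}[label=(\alph*)]
\item $qgq=0$ for all $g\in A$;
\item the ideal generated by $q$ contains the augmentation ideal;
\item $\|q\|_1\leq1$ if $K=\C$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S=\langle u,v\mid u^2,v^3\rangle\cong\mathrm{PSL}_2(\Z)$. Consider a finitely generated group $H$ equipped with an embedding of $C$ and a homomorphism from $S$. We call $H$ \emph{admissible} if it is hyperbolic relative to $C$ and the image of $S$ is suitable. We keep the names $u,v$ for the images of the generators.

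The group $H_0=C*S$ is admissible. It is hyperbolic relative to $C$ by (R1). Since $S$ is a free factor, suitability can be checked inside $S$. Take for $f_1$ the translation $z\mapsto z+1$, and for $f_2$ an element of trace $3$. No non-zero power of $f_2$ is unipotent, so they are not commensurable. We have $E_S(f_1)=\langle f_1\rangle$, while $E_S(f_2)$ preserves the pair of real fixed points of $f_2$. So these two groups intersect trivially.

Next, if $H$ is admissible and a finitely generated group $\Gamma$ is hyperbolic relative to $H$, then $\Gamma$ is admissible. Indeed, $\Gamma$ is hyperbolic relative to $C$ by (R2). By almost malnormality, an element of $\Gamma$ that conjugates an infinite-order element of $H$ into $H$ belongs to $H$. So the conditions on $f_1,f_2$ in the definition of suitability pass from $H$ to $\Gamma$.

Let $(B_n)_{n\geq0}$ be an increasing sequence of finite symmetric sets with union $S$. Put $p_n=2$ for even $n$ and $p_n=3$ for odd $n$. Given an admissible group $H_n$, we construct $H_{n+1}$ in three steps.
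\begin{enumerate}[label=(\arabic*)]
\item Let $A_n$ be the set of non-trivial elements in the image of $B_n$ in $H_n$. Proposition~\ref{prop:separate}, for the prime $p_n$, gives an overgroup $H_n^+$ and a pair $(Q_n,\chi_n)$ that separates every element of $A_n$. The group $H_n^+$ is admissible.
\item Let $\Sigma_n\geq Q_n$ be given by Lemma~\ref{lem:finite}, for the prime $p_n$. Form the amalgam $H_n^+*_{Q_n}\Sigma_n$. Add two stable letters, one conjugating $\langle u\rangle$ into $\Sigma_n$ and the other conjugating $\langle v\rangle$ into $\Sigma_n$. This is possible because $6$ divides $|\Sigma_n|$. The resulting group $\Gamma_n$ is hyperbolic relative to $H_n^+$ by (R1), so it is admissible.
\item By (R5), $\Gamma_n$ has an admissible quotient $H_{n+1}$ that is generated by $u$ and $v$.
\end{enumerate}
The homomorphisms $H_n\to\Gamma_n\to H_{n+1}$ are compatible with the maps from $C$ and $S$. Their direct limit $G$ is therefore generated by $u$ and $v$, and it contains $C$.

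Let $K$ and $A$ be as in the statement. Choose $n$ such that $p_n$ is not the characteristic of $K$ and the image of $B_n$ in $G$ contains $A$. Every element of $A$ is then the image of an element of $A_n$. Let $q\in KG$ be the image of the idempotent $q_{\chi_n}\in K\Gamma_n$. Property (a) follows from \eqref{eq:separate}. Property (c) holds because the map $\C\Gamma_n\to\C G$ does not increase the $\ell^1$-norm.

For (b), let $J$ be the ideal of $K\Gamma_n$ generated by $q_{\chi_n}$. Lemma~\ref{lem:finite}, applied to $J\cap K\Sigma_n$, shows that the normal subgroup $N(J)$ contains $\Sigma_n$. By step~(2) it contains $u$ and $v$. So the ideal of $KG$ generated by $q$ contains $1-u$ and $1-v$, and these two elements generate the augmentation ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By the Higman--Neumann--Neumann theorem, the given countable group embeds in a finitely generated infinite group $C$. Let $G$ be the group provided by Proposition~\ref{prop:limit}.

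(i) Let $I$ be a non-zero ideal of $KG$, and let $\overline K$ be an algebraic closure of $K$. Then $\overline K\otimes_KI$ is an ideal of $\overline KG$ whose intersection with $KG$ is $I$. So we may assume that $K$ is algebraically closed. Choose $f\in I$ with $f(e)=1$, and let $q$ be the idempotent associated with $A=\operatorname{supp}(f)\setminus\{e\}$. By (a) we have $q=qfq\in I$. By (b), $I$ contains the augmentation ideal, which has codimension one.

(ii) Let $I$ be a non-zero closed ideal of $\ell^1(G)$, and choose $f\in I$ with $f(e)=1$. Take a finite set $A\subseteq G\setminus\{e\}$ with $\sum_{g\notin A\cup\{e\}}|f(g)|<1$, and let $q\in\C G$ be the associated idempotent. By (a) and (c) we have
\[ \|qfq-q\|_1<1. \]
So $qfq$ is invertible in the Banach algebra $q\,\ell^1(G)\,q$, whose unit is $q$. It follows that $q\in I$. By (b), $I$ contains the augmentation ideal of $\C G$. Hence it contains its closure $\ell^1_0(G)$, which has codimension one.
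\end{proof}

\end{document}
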